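\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{open}{Open Problem}
\newcommand{\ssi}{\subseteq_i}
\newcommand{\NP}{\mathsf{NP}}

\title{On $4$-colouring and list $4$-colouring of $H$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $k\geq 5$, the complexity of \textsc{List $k$-Colouring} on $H$-free graphs is known for every graph $H$. For $k=4$, it has remained open for the linear forests that contain $P_4+P_2$ but not $P_6$, a range in which neither mim-width nor sim-width can be used. We settle all these cases. \textsc{List $4$-Colouring} is polynomial-time solvable for $H$-free graphs if $H$ is an induced subgraph of $rP_4$, $P_5+rP_2$ or $P_5+P_3+rP_1$ for some $r$, and it is $\NP$-complete otherwise. This completes the classification for all $k\geq 4$.

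Our hardness results do not need lists: \textsc{$4$-Colouring} is $\NP$-complete for $H$-free graphs when $H$ is $P_5+P_4$, $P_5+P_3+P_2$ or $P_6+P_3$. As a consequence, we also determine the complexity of \textsc{$4$-Colouring} on $H$-free graphs for every $H$, except when $H=P_6+sP_2+tP_1$ with $s+t\geq 1$.
\end{abstract}

{\small\textbf{\textit{Keywords---}} List colouring, $H$-free graph, linear forest, complexity dichotomy, VC-dimension}

\section{Introduction}

One of the main classification projects in algorithmic graph theory asks for which graphs $H$ the problems \textsc{$k$-Colouring} and \textsc{List $k$-Colouring} become tractable on $H$-free graphs, that is, on graphs with no induced copy of $H$. We refer to \cite{GJPS17} for a survey. For $k\geq 3$, both problems are $\NP$-complete if $H$ contains a cycle \cite{EHK98} or an induced claw \cite{Hol81,LG83}. The question therefore concerns \emph{linear forests}, the disjoint unions of paths.

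For every $k$, \textsc{List $k$-Colouring} is polynomial-time solvable for $P_5$-free graphs \cite{HKLSS10}, for $(P_5+rP_1)$-free graphs \cite{CGKP15} and for $rP_3$-free graphs \cite{CHS24,HLS22}. On the other hand, \textsc{List $4$-Colouring} is $\NP$-complete for $P_6$-free graphs \cite{GPS14}, and \textsc{List $5$-Colouring} is $\NP$-complete for $(P_4+P_2)$-free graphs \cite{CGKP15}. These results give the following dichotomy, where $\ssi$ denotes the induced subgraph relation.

\begin{theorem}[Hajebi et al.\ \cite{HLS22}, Chudnovsky et al.\ \cite{CHS24}]\label{five}
Let $k\geq 5$. \textsc{List $k$-Colouring} is polynomial-time solvable for $H$-free graphs if $H\ssi rP_3$ or $H\ssi P_5+rP_1$ for some $r$, and it is $\NP$-complete otherwise.
\end{theorem}

Without lists, Rz\k{a}\.zewski \cite{Rza26} recently proved hardness for $(P_4+P_2)$-free graphs when $k\geq 6$. At the other end, \textsc{List $3$-Colouring} can be solved in quasi-polynomial time for every linear forest $H$ \cite{PPR21}, so no $\NP$-hard case is expected for $k=3$. For $k=4$, the position of the boundary has been unclear. \textsc{$4$-Colouring} is polynomial-time solvable for $P_6$-free graphs \cite{CSZ24} and $\NP$-complete for $P_7$-free graphs \cite{Hua16}. To the best of our knowledge, neither problem has been resolved for any linear forest that contains $P_4+P_2$ but not $P_6$.

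Width parameters offer a uniform explanation of several of the known algorithms. Yes-instances of \textsc{List $k$-Colouring} are $K_{k+1}$-free, and the problem is tractable on classes whose mim-width, or even sim-width, is bounded and quickly computable \cite{BHMP22,MY23}. This led to the study of the mim-width of $(K_r,H)$-free graphs, which also revealed the limits of the method. Brettell et al.\ \cite{BHMPP22} showed that $(K_4,P_4+P_2)$-free graphs have unbounded mim-width, and Munaro and Yang \cite{MY23} showed the same for $(K_5,P_3+P_2+P_1)$-free graphs. For $K_r$-free graphs, unbounded mim-width implies unbounded sim-width (see \cite{MY23}). Hence no remaining case of the following problem can be solved by bounding one of these parameters on the whole class of $(K_5,H)$-free graphs.

\begin{open}[see \cite{GJPS17}]\label{mainopen}
Determine, for every graph $H$, the complexity of \textsc{List $4$-Colouring} and of \textsc{$4$-Colouring} on $H$-free graphs.
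\end{open}

\subsection{Our Results}

We solve Open Problem~\ref{mainopen} completely for \textsc{List $4$-Colouring}, and up to one family of graphs $H$ for \textsc{$4$-Colouring}.

\subsubsection{The classification}

\begin{theorem}\label{list}
\textsc{List $4$-Colouring} is polynomial-time solvable for $H$-free graphs if, for some $r\geq 1$,
\[
H\ssi rP_4,\qquad H\ssi P_5+rP_2\qquad\text{or}\qquad H\ssi P_5+P_3+rP_1,
\]
and it is $\NP$-complete otherwise.
\end{theorem}

Together, Theorems~\ref{five} and~\ref{list} classify \textsc{List $k$-Colouring} on $H$-free graphs for all $k\geq 4$ and all $H$.

\begin{theorem}\label{plain}
Let $H$ be a graph. Then one of the following holds:
\begin{itemize}
\item $H$ is an induced subgraph of $P_6$, $rP_4$, $P_5+rP_2$ or $P_5+P_3+rP_1$ for some $r$, and \textsc{$4$-Colouring} is polynomial-time solvable for $H$-free graphs;
\item $H$ is not a linear forest, or $H$ has an induced $P_7$, $P_5+P_4$, $P_5+P_3+P_2$ or $P_6+P_3$, and \textsc{$4$-Colouring} is $\NP$-complete for $H$-free graphs;
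\item $H=P_6+sP_2+tP_1$ with $s+t\geq 1$.
\end{itemize}
\end{theorem}

We do not determine the complexity in the last case.

\subsubsection{The methods}

All our algorithms start with the same reduction (Section~\ref{sec:sat}). It produces polynomially many \emph{saturated} instances. In such an instance, any small configurations that occur at all also occur simultaneously, in such a way that edges between them only join vertices with disjoint lists. With four colours such edges are rare, and so the absence of a disconnected graph $H$ turns into strong local conditions. The closest earlier statement is the reduction of \cite{CHS24}, which removes from an $rP_3$-free graph the induced copies of $P_3$ whose lists share a colour. A quasi-polynomial branching that reduces from $rH$-free to $H$-free graphs appears in \cite{GL20}. We obtain a polynomial bound from the familiar combination of duality and $\varepsilon$-nets, which was applied to separating cliques from independent sets in \cite{BLT14}.

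The local conditions are of two kinds. For $rP_4$-free graphs, each colour is confined to a cograph, and the vertices with three or four admissible colours can be eliminated (Section~\ref{sec:p4}). In the other two cases, the colours split into two pairs and each pair is confined to a $P_5$-free graph (Section~\ref{sec:p5}). Splitting the colours in this way before calling \textsc{$2$-Sat} is an idea of \cite{CSZ24}, and encoding a Helly family of constraints in \textsc{$2$-Sat} goes back at least to \cite{CCHS10}. The hardness results are in Section~\ref{sec:hard}. The first of our two constructions modifies the clause gadget of \cite{GPS14}.

\section{Preliminaries}

Graphs are finite and simple. We write $P_n$ for the path on $n$ vertices, $G+H$ for the disjoint union and $rG$ for the disjoint union of $r$ copies of $G$. For a vertex set $X$, let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and let $N[X]=X\cup N(X)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them, and \emph{complete} to each other if they are disjoint and all edges between them are present. Two vertices are \emph{twins} if they have the same neighbours apart from each other. Adding a twin of a vertex to a $P_4$-free graph creates no induced $P_4$.

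An \emph{instance} is a pair $(G,L)$, where $L(v)\subseteq[4]=\{1,2,3,4\}$ for each vertex $v$. A \emph{colouring} of it is a proper colouring of $G$ that gives each $v$ a colour in $L(v)$. Two instances are \emph{equivalent} if both or neither have a colouring. A list, or its vertex, is \emph{big} if the list has at least three colours. We abbreviate $\{1,2\}$ to $12$, and so on, and write $\overline\tau=[4]\setminus\tau$. If two lists of size at least $2$ are disjoint, then they are \emph{complementary} pairs $\tau$ and $\overline\tau$. An edge is \emph{active} if the lists of its ends intersect. Inactive edges impose no constraint.

To \emph{propagate} is to repeat the following step while possible: take a vertex whose list has one colour, give it this colour, remove the colour from the lists of its neighbours, and delete the vertex. Propagation \emph{fails} if an empty list appears. This does not depend on the order of the steps.

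\begin{theorem}[Edwards \cite{Edw86}, Ho\`ang et al.\ \cite{HKLSS10}]\label{known}
An instance $(G,L)$ can be solved in polynomial time if it has no big vertices, or if $G$ is $P_5$-free.
\end{theorem}

A family of sets \emph{shatters} a set $T$ if every subset of $T$ is the intersection of $T$ with a member of the family. Its \emph{VC-dimension} is the largest size of a shattered set. Bounded VC-dimension is preserved by taking unions of boundedly many sets and by passing to the dual set system (see \cite[Chapter~10]{Mat02}).

\begin{theorem}[Vapnik and Chervonenkis \cite{VC71}]\label{vc}
For all $d$ and $\delta>0$ there is $m$ with the following property. Given a family of VC-dimension at most $d$ on a finite probability space, there is a non-empty sequence of at most $m$ points such that, for each set in the family, the fraction of the sequence lying in the set differs from the probability of the set by less than $\delta$.
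\end{theorem}

\section{Saturated instances}\label{sec:sat}

A \emph{pattern} is a graph $F$ on at most seven vertices together with a set $M(x)\subseteq[4]$ of size at least $2$ for each vertex $x$. A \emph{copy} of the pattern in $(G,L)$ is an isomorphism $f$ from $F$ to an induced subgraph of $G$ such that $M(x)\subseteq L(f(x))$ for all $x$. We call $M(x)$ the \emph{type} of $f(x)$ in this copy. Two copies, of the same or of different patterns, are \emph{independent} if they are vertex-disjoint and every edge between them joins vertices of complementary types.

An instance is \emph{$N$-saturated} if all its lists have size at least $2$ and the following holds: whenever each of $N$ patterns, not necessarily distinct, has a copy, these patterns have pairwise independent copies. In this section we show the following.

\begin{theorem}\label{sat}
Fix a bipartite graph $H$ and an integer $N$. Given an instance $(G,L)$ with $G$ being $H$-free, we can compute in polynomial time a family of $N$-saturated instances on induced subgraphs of $G$ such that $(G,L)$ has a colouring if and only if some member of the family has one.
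\end{theorem}

The next lemma is well known, and we include its short proof.

\begin{lemma}\label{vcdim}
For every bipartite graph $H$, the neighbourhoods in $4$-colourable $H$-free graphs have bounded VC-dimension.
\end{lemma}

\begin{proof}
Let $h=|V(H)|$. If a set of $4h2^{4h}$ vertices is shattered, then so is an independent set $T$ of size $h2^{4h}$. Label the vertices of $T$ by subsets of $\{1,\dots,4h\}$, using each label $h$ times. For each $j\leq 4h$, choose a vertex $z_j$ whose neighbours in $T$ are those with $j$ in their label. The vertices $z_j$ are distinct and lie outside $T$, and some $h$ of them form an independent set. The subgraph induced by these and $T$ contains an induced copy of every bipartite graph with at most $h$ vertices on each side, a contradiction.
\end{proof}

The \emph{conflict graph} $\widehat G$ of $(G,L)$ has a vertex $(v,i)$ for each $v\in V(G)$ and $i\in L(v)$. Its edges are $(v,i)(v,j)$ for $i\neq j$, and $(u,i)(v,i)$ for $uv\in E(G)$. Every colouring, viewed as a set of pairs, is an independent set of $\widehat G$. An \emph{obstacle} is a set of at most $28$ vertices of $\widehat G$ inducing a graph without isolated vertices. A copy $f$ of a pattern gives the obstacle $\{(f(x),i):i\in M(x)\}$, and two copies are independent if and only if their obstacles are anticomplete.

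A set $D\subseteq V(\widehat G)$ is \emph{$b$-definable} if there is a set $R$ of at most $b$ vertices such that whether a vertex belongs to $D$ depends only on its neighbours in $R$. For fixed $b$, the $b$-definable sets can be listed in polynomial time. The union of a $b$-definable and a $b'$-definable set is $(b+b')$-definable.

\begin{lemma}\label{kill}
For every bipartite graph $H$ and every $N\geq1$ there is $b$ with the following property. Let $G$ be $4$-colourable and $H$-free, let $I$ be an independent set of $\widehat G$, and let $\mathcal P_1,\dots,\mathcal P_N$ be families of obstacles. Suppose that we cannot choose one obstacle from each family so that the chosen obstacles are pairwise anticomplete. Then, for some $j$, there is a $b$-definable set that is disjoint from $I$ and meets every member of $\mathcal P_j$.
\end{lemma}

\begin{proof}
Say that a vertex \emph{sees} an obstacle if it has a neighbour in it. Two obstacles are anticomplete if and only if no vertex of the first sees the second. A neighbourhood in $\widehat G$ consists of a set $\{(u,i):u\in N(v)\}$, restricted to $V(\widehat G)$, and at most three further vertices. By Lemma~\ref{vcdim}, the relation of seeing therefore has bounded VC-dimension in both directions.

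We use induction on $N$. If $\mathcal P_N$ is empty, as it must be for $N=1$, take the empty set. Otherwise let $\delta=1/(56N)$. By the minimax theorem, one of the following two cases occurs.

\textbf{Case 1:} There is a distribution on $I$ under which each member of $\mathcal P_N$ is seen with probability at least $\delta$. By Theorem~\ref{vc}, there is a set $S\subseteq I$ of bounded size such that each member of $\mathcal P_N$ is seen by a vertex of $S$. The set of vertices with a neighbour in $S$ is as required.

\textbf{Case 2:} There is a distribution on $\mathcal P_N$ such that each vertex of $I$ sees a random member with probability less than $\delta$. By Theorem~\ref{vc}, there are $Q_1,\dots,Q_m\in\mathcal P_N$, with $m\geq1$ bounded, such that each vertex of $I$ sees fewer than $2\delta m$ of them. Let $D_0$ be the set of vertices that see at least $2\delta m$ of them. For each $a\leq m$, apply induction to the subfamilies of $\mathcal P_1,\dots,\mathcal P_{N-1}$ consisting of the obstacles anticomplete to $Q_a$. This gives an index $j_a$ and a set $D_a$. Some $j$ equals $j_a$ for at least $m/N$ values of $a$.

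The set $D_0\cup D_1\cup\dots\cup D_m$ is disjoint from $I$ and is $b$-definable for a bounded $b$. Suppose that $P\in\mathcal P_j$ misses $D_0$. Then its vertices together see fewer than $56\delta m=m/N$ of the $Q_a$. Hence $P$ is anticomplete to some $Q_a$ with $j_a=j$, and so it meets $D_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sat}]
We propagate, and discard the instance if this fails. We then test by brute force whether the instance is $N$-saturated, and output it if so. Otherwise we find $N$ patterns that have copies but no pairwise independent copies. Let $b$ be given by Lemma~\ref{kill}. For each $b$-definable set $D$, remove $i$ from $L(v)$ for all $(v,i)\in D$. If one of the $N$ patterns has no copy afterwards, recurse on the resulting instance.

A colouring of an output instance gives a colouring of $(G,L)$. Conversely, suppose that $I$ is a colouring of the current instance. Applying Lemma~\ref{kill} to the obstacles of the $N$ patterns shows that $I$ is also a colouring of one of the instances on which we recurse. Finally, a pattern without copies cannot acquire one when vertices or colours are deleted. So the depth of the recursion is at most the number of patterns, which is a constant.
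\end{proof}

\section{Graphs with no induced $rP_4$}\label{sec:p4}

For $i\in[4]$, let $V_i$ be the set of vertices that are big or have $i$ in their list. An instance is \emph{cographic} if $G[V_i]$ is $P_4$-free for every $i$. Any two lists of vertices in $V_i$ intersect, so independent copies of an induced $P_4$ in $V_i$, taken with its lists, are anticomplete. Hence every $r$-saturated instance on an $rP_4$-free graph is cographic. In this section we solve cographic instances.

\begin{observation}\label{same}
Let $c$ be a big vertex of a cographic instance, and let $u,u'\in V_i$ be non-adjacent neighbours of $c$. Then $u$ and $u'$ have the same neighbours in $V_i\setminus N[c]$.
\end{observation}

Indeed, a neighbour $w$ of $u$ alone would give the induced path $u'cuw$.

An instance is \emph{clean} if all lists have size at least $2$, all edges are active, and for all $v$ and $i\in L(v)$, propagation does not fail when $L(v)$ is replaced by $\{i\}$. By deleting colours, vertices and inactive edges, we can in polynomial time reject a cographic instance or turn it into an equivalent clean cographic instance.

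\begin{lemma}\label{single}
Let $c$ be a big vertex with no big neighbour in a clean cographic instance $(G,L)$. If $G-c$ has a colouring, then so does $G$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a colouring of $G-c$. For $u\in N(c)$, let $\varphi'(u)$ be the other colour in $L(u)$. Define a digraph on $N(c)$ by letting $u\to u'$ if $uu'$ is an edge and $\varphi(u)=\varphi'(u')$. In this situation, propagating the colour $\varphi(u)$ from $u$ gives $u'$ the colour $\varphi(u')$. Likewise, propagating $\varphi'(u')$ from $u'$ gives $u$ the colour $\varphi'(u)$.

The digraph is acyclic. Indeed, $\varphi$ takes at least two values on a directed cycle, so the cycle has a vertex $u$ with $\varphi(u)\in L(c)$. Give $c$ the colour $\varphi(u)$ and propagate. Then $u$ receives $\varphi'(u)$, and going backwards along the cycle, every vertex $v$ on it receives $\varphi'(v)$. In particular the successor of $u$ receives $\varphi(u)$, the colour of $c$. So propagation fails, a contradiction.

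Say that $w\notin N[c]$ \emph{pins} $u\in N(c)$ if $w$ is adjacent to $u$ and $\varphi(w)=\varphi'(u)$. Let $F$ be the set of vertices that can be reached in the digraph from a pinned vertex, including the pinned vertices themselves.

\begin{claim}\label{free}
Some colour $a\in L(c)$ does not belong to $\varphi(F)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{free}]
Suppose that $L(c)\subseteq\varphi(F)$. Call $u\in F$ a \emph{source} if it has no in-neighbour in $F$. A source $u$ is pinned by some $w$, of colour $t$ say. If some $q\in F$ had $\varphi(q)=t$, then $q$ would be non-adjacent to $w$, and hence adjacent to $u$ by Observation~\ref{same}. This would give $q\to u$. So $t\notin\varphi(F)$. As $c$ is big, $t$ is the only colour outside $L(c)$, and it is the same for all sources.

Choose $w$ to pin as many sources as possible. Suppose that it does not pin a source $u'$, and let $w'$ pin $u'$. By the choice of $w$, some source $u$ is pinned by $w$ but not by $w'$. Then $u$ is adjacent to $u'$ by Observation~\ref{same}, and $wuu'w'$ is an induced path in $V_t$, a contradiction. So $w$ pins all sources. Since the digraph is acyclic, propagating $t$ from $w$ gives every $u\in F$ the colour $\varphi(u)$. This empties $L(c)$, again a contradiction.
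\end{proof}

Let $R$ be the set of vertices of $N(c)$ from which a vertex of colour $a$ can be reached, including those of colour $a$. Then $R\cap F=\varnothing$. Give $c$ the colour $a$ and recolour each $u\in R$ with $\varphi'(u)$. All these colours are obtained by propagating $a$ from $c$, so there is no conflict inside $R\cup\{c\}$. No vertex of $N(c)\setminus R$ has colour $a$. Finally, suppose that $u\in R$ has a neighbour $v\notin R\cup\{c\}$ of colour $\varphi'(u)$. If $v\in N(c)$, then $v\to u$, and so $v\in R$. Otherwise $v$ pins $u$, and so $u\in F$. Both are impossible.
\end{proof}

It remains to remove the edges between big vertices. Let $K$ be the vertex set of a component, with at least two vertices, of the subgraph induced by the big vertices. Let $U$ be the set of vertices of $N(K)$ that have a neighbour outside $N[K]$. A set $S$ of one or two colours is \emph{feasible} if $G[N[K]]$ has a colouring that uses only colours of $S$ on $U$.

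\begin{lemma}\label{replace}
Let $(G,L)$ be clean and cographic, and let $K$ be as above. Given the feasible sets, we can in polynomial time reject the instance or construct an equivalent cographic instance with fewer edges between big vertices and at most ten additional vertices.
\end{lemma}

\begin{proof}
We begin with four facts.
\begin{enumerate}[(a)]
\item \emph{$U$ is complete to $K$. Hence colourings of $G[N[K]]$ use at most two colours on $U$.} Otherwise some $u\in U$ is adjacent to $c$ but not to $c'$, for an edge $cc'$ of $K$. Let $w\notin N[K]$ be a neighbour of $u$, and let $i\in L(u)\cap L(w)$. Then $c'cuw$ is an induced path in $V_i$.
\item \emph{Two neighbours of a big vertex $c$ that have the same list of size $2$ are non-adjacent.} Otherwise propagation fails when $c$ is given a colour of that list.
\item \emph{If $v\in N(K)$ has the same list as some $u\in U$, then $v\in U$, and $v$ and $u$ have the same neighbours outside $N[K]$.} This follows from (a), (b) and Observation~\ref{same}.
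\item \emph{Let $\psi$ and $\psi'$ be colourings of $G[U]$, where $\psi$ uses exactly the two colours $i,j$, and $\psi'$ uses no other colour. Then every colouring of $G-N[K]$ compatible with $\psi$ is compatible with $\psi'$.} Let $\psi'(u')=i$. By Observation~\ref{same}, it suffices to find a vertex $u$ with $\psi(u)=i$ that is equal or non-adjacent to $u'$. If some vertex of $U$ has $i$ but not $j$ in its list, then it has colour $i$ in both colourings, and we take this vertex. Otherwise all vertices of $U$ with $i$ in their list have the same list, and by (b) any $u$ with $\psi(u)=i$ will do.
\end{enumerate}

If no set is feasible, we reject by (a). Otherwise we delete $N[K]\setminus U$. For each set $S$ of three colours, and for each infeasible set $S$ of two colours, we add a vertex with list $S$ whose neighbourhood is $U$. This amounts to replacing one vertex of $K$ by twins, so the new instance is cographic. By (a), a colouring of $G$ gives a colouring of the new instance. Conversely, a colouring of the new instance uses on $U$ either a feasible pair of colours or at most one colour. In the first case, (d) gives a colouring of $G$. The same conclusion is immediate if $U$ is empty or the single colour forms a feasible set.

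So we are done unless there is a colour $i$ such that $U$ is independent, all lists on $U$ contain $i$, and $\{i\}$ is infeasible. Assume this is the case. Then $U$ does not carry three different lists. If it did, a colouring of $G[N[K]]$ would use $i$ on $U$, by (a), and hence not on $K$. By (c), no vertex of $N(K)\setminus U$ would have $i$ in its list. We could then recolour all of $U$ with $i$, a contradiction.

By (c), vertices of $U$ with equal lists are twins in the new instance. Suppose first that all of them have the list $\{i,j\}$ and that $\{j\}$ is feasible. Every colouring of $G$ uses $j$ on $U$, so replacing the lists on $U$ by $\{j\}$ gives an equivalent instance.

In the remaining case, every colouring of $G[N[K]]$ uses exactly two colours on $U$. We keep only two vertices $u,u'$ of $U$, with different lists if $U$ carries two lists, and we add the edge $uu'$. Whenever $u,u'\in V_l$, they are twins in the subgraph induced by $V_l$, so the instance stays cographic. In a colouring of $G$, some two vertices of $U$ with lists $L(u)$ and $L(u')$ have different colours, and we can transfer these colours to $u$ and $u'$. Conversely, a colouring of the new instance gives $u$ and $u'$ a feasible pair of colours. We give each deleted vertex of $U$ the colour of a retained twin and apply (d).
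\end{proof}

\begin{theorem}\label{p4}
Cographic instances can be solved in polynomial time. Consequently, for every $r$, \textsc{List $4$-Colouring} is polynomial-time solvable for $rP_4$-free graphs.
\end{theorem}

\begin{proof}
We apply Lemma~\ref{replace} until the big vertices form an independent set, and then delete them one by one using Lemma~\ref{single}. Before each step we make the instance clean. Theorem~\ref{known} finishes the computation.

We still have to compute the feasible sets. The graph $G[K]$ is connected and $P_4$-free, so $K$ splits into two non-empty sets $K_1$ and $K_2$ that are complete to each other. They receive disjoint sets of colours. To test $S$, we try each partition of $\bigcup_{c\in K}L(c)$ into non-empty sets $C_1$ and $C_2$. We intersect the lists on $K_1$, $K_2$ and $U$ with $C_1$, $C_2$ and $S$, respectively, and solve $G[N[K]]$ recursively. In such a subinstance, all big vertices have the same list of size $3$. The big vertices added by Lemma~\ref{replace} have no big neighbours. Hence the subinstances at the next level have no big vertices, and the recursion has depth at most $2$.

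The last assertion follows from Theorem~\ref{sat}.
\end{proof}

\section{Graphs with no induced $P_5+rP_2$ or no induced $P_5+P_3+rP_1$}\label{sec:p5}

Consider an instance whose lists have size at least $2$. Let $A$ be the set of vertices with list $12$, let $B$ be the set of vertices with list $34$, and let $Y$ be the set of all other vertices. The instance is \emph{two-sided} if, after a suitable permutation of the colours, $G[Y]$ is $P_3$-free and both $G-A$ and $G-B$ are $P_5$-free. We first reduce to two-sided instances (Section~\ref{sec:red}). We then solve a class of constraint satisfaction problems (Section~\ref{sec:csp}) and show that two-sided instances fall into this class (Section~\ref{sec:two}).

\subsection{Reduction to two-sided instances}\label{sec:red}

\begin{lemma}\label{reduce}
Let $H=P_5+rP_2$ or $H=P_5+P_3+rP_1$, and let $(G,L)$ be a $(3r+30)$-saturated instance with $G$ being $H$-free. In polynomial time, we can solve $(G,L)$ or find an equivalent two-sided instance.
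\end{lemma}

\begin{proof}
We exhaustively apply two rules, neither of which changes a list.
\begin{itemize}
\item If some colour of $L(v)$ is in the list of no neighbour of $v$, delete $v$.
\item Suppose that, in a component of the graph formed by the active edges, every big vertex is adjacent to all other vertices. If it has more than four big vertices, reject. Otherwise solve it by trying all colours for its big vertices and using Theorem~\ref{known}, and then reject or delete it.
\end{itemize}
Let $G'$ be the remaining graph. By Theorem~\ref{known}, we may assume that $G'$ contains an induced $P_5$. By the second rule, $G'$ also contains an induced path $cuw$ in which $c$ is big and $uw$ is active. We show that $(G',L)$ is two-sided.

Below, an induced subgraph with its lists is regarded as a pattern. All copies are taken in $G$, and the copies chosen in one step are pairwise independent. Note that a vertex of big type has no neighbour in another copy.

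Call a pair of colours $\tau$ \emph{exposed} if $G$ has a copy of a five-vertex path whose types are, in order, a big set, $\tau$, $\overline\tau$, $\tau$ and a big set. We use the following fact.
\begin{quote}
$(*)$ Suppose that a vertex of one copy has neighbours of the same type $\tau$ in two other copies, and that each of these has a neighbour of big type in its own copy. Then $\tau$ is exposed.
\end{quote}

\textbf{Case 1:} $H=P_5+rP_2$. Take a copy of the $P_5$ and $r+5$ copies of the edge $cu$. The latter are pairwise anticomplete, so at least six of them have a neighbour in the $P_5$. By $(*)$, some pair is exposed, say $12$. Let $\pi$ be the corresponding pattern. A copy of $\pi$ is anticomplete to every independent copy of a pattern taken from $G[Y]$. Hence $G[Y]$ has no active edge, as $r$ copies of such an edge and a copy of $\pi$ would induce $H$.

By the first rule, $c$ therefore has a neighbour $a\in A$ and a neighbour in $B$. If $G-B$ contained an induced $P_5$, then a copy of it and $r$ copies of $ca$ would induce $H$. So $G-B$ is $P_5$-free, and by symmetry so is $G-A$.

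Suppose that $G'[Y]$ has an edge $yy'$. Its ends have complementary lists. By the first rule, $y$ lies on an active edge $yz$, and we may assume by symmetry that $z\in A$. Take a copy of $\pi$ and $3r$ copies of the pattern induced by $\{z,y,y'\}$. If the $y'$ of one copy were adjacent to the $y$ of two other copies, we would obtain an induced path of the form $z\,y\,y'\,y\,z$. The types on this path show that none of its vertices is in $B$, a contradiction. So each $y'$ is adjacent to the $y$ of at most one other copy. A digraph of maximum out-degree $1$ is $3$-colourable, and so $r$ of the copies of $yy'$ are pairwise anticomplete. With the copy of $\pi$, they induce $H$. Hence $G'[Y]$ is edgeless.

\textbf{Case 2:} $H=P_5+P_3+rP_1$. We can add $r$ copies of the vertex $c$ to any choice of copies. So no chosen copies contain an induced $P_5+P_3$.

We first show that, after permuting the colours, $G[Y]$ is $P_3$-free. If some pair is exposed, we may assume that it is $12$, and then the statement follows as in Case~1. Suppose that no pair is exposed. Take a copy of the $P_5$ and eleven copies of $cuw$. Each of the latter has a neighbour in the $P_5$. By $(*)$, in at most five of them is $u$ adjacent to the $P_5$. So some vertex $s$ of the $P_5$ is adjacent to $w$, but not to $u$, in two copies. These two copies are anticomplete, and we obtain a copy of a seven-vertex path $\pi'$ of the form
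\[
c\,u\,w\,s\,w\,u\,c,
\]
in which the types of $w$ and $s$ are complementary. We may assume that they are $12$ and $34$. Suppose that $G[Y]$ contains an induced $P_3$, and take a copy of it together with four copies of $\pi'$. By $(*)$, each vertex of the $P_3$ is adjacent to a $u$ in at most one of the four copies. In some copy, the middle five vertices are thus anticomplete to the $P_3$, a contradiction.

Now suppose that $G-B$ contains an induced $P_5$, and take $27$ copies of it. An edge between two copies joins complementary types other than $12$ and $34$, so both its ends are in $Y$. As $G[Y]$ is $P_3$-free, no vertex of the first copy is adjacent to the vertices in the same position of two other copies. Hence at most $25$ copies have a neighbour in the first one, and we find an induced $2P_5$, a contradiction. The argument for $G-A$ is symmetric.
\end{proof}

\subsection{Constraints with laminar tests}\label{sec:csp}

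We consider constraint satisfaction problems with domains of bounded size, in which every constraint involves two distinct variables. Several constraints may involve the same pair. Each variable $x$ comes with a family of subsets of its domain, called \emph{tests}, that includes the empty set and the whole domain. This family is \emph{laminar}: any two tests are disjoint or nested.

For a constraint $R$ on $x$ and $y$, and a set $W$ of values of one of them, let $R(W)$ be the set of values of the other that are compatible with some value in $W$. We say that $R$ is \emph{tame at $x$} if $R(W)$ is a test of $x$ for every set $W$ of values of $y$. Otherwise $R$ is \emph{wild at $x$}.

\begin{lemma}\label{csp}
Suppose that each variable lies in at most two constraints, or has at most one constraint that is wild at it. Then satisfiability can be decided in polynomial time.
\end{lemma}

\begin{proof}
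We first repeatedly eliminate a variable that lies in at most two constraints. If it has two constraints leading to distinct variables, we replace them by their composition. This preserves tameness at each of the two outer ends. If its constraints lead to a single variable, we restrict the domain and the tests of that variable to the values that extend. If it has no constraints, we check that its domain is non-empty. Afterwards, every variable has at most one constraint that is wild at it.

Draw an arc $x\to y$ for each constraint that is wild at $x$ and tame at $y$. Each variable has at most one outgoing arc, so the directed cycles are vertex-disjoint. Introduce a Boolean variable $[x\in T]$ for each variable $x$ and each test $T$ of $x$. Let $\Phi$ consist of all clauses with at most two literals that are implied by the domain of one variable, by one constraint, or by the constraints forming one directed cycle. These clauses can be computed by dynamic programming. A solution clearly gives a satisfying assignment of $\Phi$.

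Conversely, fix a satisfying assignment of $\Phi$. The true tests of $x$ include the domain, are non-empty and pairwise intersect. They therefore form a chain, and we let $T_x$ be the smallest one. We will choose a value in $T_x$ for every $x$. Let $R$ be a constraint on $x$ and $y$.
\begin{itemize}
\item If $R$ is tame at both ends, then every pair in $T_x\times T_y$ satisfies it. Indeed, let $(a,b)$ violate $R$. Put $T'=R(\{a\})$ and $T=R(W)$, where $W$ is the complement of $T'$. Then $a\notin T$ and $b\notin T'$, and $R$ implies $[x\in T]\vee[y\in T']$. Hence $a\notin T_x$ or $b\notin T_y$.
\item If $R$ is wild at both ends, then some pair in $T_x\times T_y$ satisfies it, as otherwise $\Phi$ would contain $\neg[x\in T_x]\vee\neg[y\in T_y]$.
\item If $R$ gives an arc $x\to y$, then it implies $\neg[x\in T_x]\vee[y\in R(T_x)]$. So $T_y\subseteq R(T_x)$: every value in $T_y$ is compatible with some value in $T_x$.
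\end{itemize}
The constraints of the second kind are pairwise disjoint, and their variables have no outgoing arc. So we can choose values for all variables without an outgoing arc. It suffices to choose values on each directed cycle, since all remaining variables can then be assigned backwards along the arcs.

Consider a directed cycle. Suppose that, for one of its arcs $x\to y$, a single value in $T_x$ is compatible with all of $T_y$. Then we give $x$ this value and go backwards around the cycle. So suppose that there is no such arc, and let $R$ be the constraint of an arc $x\to y$ of the cycle. By laminarity, each set $R(\{a\})$ with $a\in T_x$ is disjoint from $T_y$ or properly contained in it. Some $R(\{a\})$ is a non-empty subset of $T_y$. If some $R(\{a'\})$ with $a'\in T_x$ were non-empty and disjoint from $T_y$, then the tests $R(\{a,a'\})$ and $T_y$ would violate laminarity. Hence $R(T_x)=T_y$ for every arc of the cycle.

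Fix a variable $x$ on the cycle. The constraints of the cycle have a solution with $x\in T_x$, as otherwise $\Phi$ would contain $\neg[x\in T_x]$. By the equalities just proved, this solution has $y\in T_y$ for every $y$ on the cycle.
\end{proof}

\subsection{Solving two-sided instances}\label{sec:two}

Let $(G,L)$ be two-sided. The components of $G[Y]$ are cliques, which we call \emph{cells}. The components of $G[A]$ and of $G[B]$ are called \emph{blocks}. We reject if a cell has more than four vertices or a block is not bipartite. Each block then has two \emph{sides}, one of which is empty if the block is a single vertex. In a colouring, each side is monochromatic. Edges between $A$ and $B$ are inactive.

A block $K$ is \emph{dominated} by another block $K'$ with the same list if their sides can be matched so that every vertex of $Y$ adjacent to a side of $K$ is adjacent to the matched side of $K'$. Such a block $K$ can copy the colours of $K'$, and so we delete it. If $y\in Y$ has neighbours in both sides of a block, we remove the two colours of this block from $L(y)$ and propagate. These operations do not enlarge $Y$, $A\cup Y$ or $B\cup Y$, and so the instance stays two-sided. We may therefore assume the following:
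\begin{quote}
No block is dominated, and no vertex of $Y$ has neighbours in both sides of a block.
\end{quote}

A block is \emph{shared} if it is adjacent to at least two cells. The next two lemmas concern the $P_5$-free graph $G-A$. By symmetry, they also hold for $G-B$.

\begin{lemma}\label{key}
Let $K,K'\subseteq B$ be blocks, and let $y\in Y$ have a neighbour in $K$ but none in $K'$. Suppose that two cells, neither containing $y$, are each adjacent to both $K$ and $K'$. Then $K'$ is a single vertex, and each of its neighbours in $Y$ outside the cell of $y$ is adjacent to the same side of $K$ as $y$.
\end{lemma}

\begin{proof}
Let $Q$ be one of the two cells. A shortest path from $y$ to $K'$ within $\{y\}\cup K\cup Q\cup K'$ has at least four vertices, and hence exactly four. It is of the form $ybqb'$ with $b\in K$, $q\in Q$ and $b'\in K'$. A neighbour of $b'$ in $K'$ would be non-adjacent to $q$ and would extend this path to an induced $P_5$. So $K'=\{b'\}$. For the same reason, each neighbour of $b'$ in $Y$ that lies neither in $Q$ nor in the cell of $y$ is adjacent to $b$. Repeating the argument with the other cell covers the neighbours of $b'$ in $Q$.
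\end{proof}

\begin{lemma}\label{structure}
Let $\Gamma$ be a component of $G-A$ with at least three cells and at least two shared blocks. Then $\Gamma$ has a cell $Q^*$ such that:
\begin{enumerate}[(i)]
\item all shared blocks of $\Gamma$ have the same neighbours in $Y\setminus Q^*$;
\item at most one shared block of $\Gamma$ has an edge, and no cell other than $Q^*$ is adjacent to both sides of such a block.
\end{enumerate}
\end{lemma}

\begin{proof}
All blocks and cells below are in $\Gamma$. If two blocks are adjacent to a common cell, then their sets of adjacent cells are nested. Otherwise we would have a sequence cell, block, cell, block, cell in which exactly the consecutive members are adjacent, and this contains an induced $P_5$. Since $\Gamma$ is connected, some block is therefore adjacent to all cells. If a shared block were not adjacent to some cell, then Lemma~\ref{key}, applied with $y$ in that cell, would show that it is dominated. So every shared block is adjacent to every cell.

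For shared blocks $K$ and $K'$, let $\Delta(K,K')$ be the set of vertices of $Y$ adjacent to exactly one of them. We claim that this set is contained in one cell. Suppose that it contains vertices $y,y'$ of different cells, where $y$ is adjacent to $K$. By Lemma~\ref{key}, $K'$ is a single vertex and $y'$ is also adjacent to $K$. Apply Lemma~\ref{key} to both $y$ and $y'$. A neighbour of $K'$ in a third cell shows that $y$ and $y'$ are adjacent to the same side of $K$. Then every neighbour of $K'$ in $Y$ is adjacent to this side, and $K'$ is dominated. This proves the claim.

Fix a shared block $K_0$. Since $\Delta(K,K')$ is the symmetric difference of $\Delta(K_0,K)$ and $\Delta(K_0,K')$, the claim implies that all these sets lie in a single cell. Hence some vertex of $Y$ is adjacent to all shared blocks. If two of these blocks had an edge, this vertex would be the middle of an induced $P_5$. So at most one shared block has an edge. If none has, we are done. Let $K$ be the shared block with an edge.

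Suppose that $\Delta(K,K')$ contains a vertex $y$, for some shared block $K'$. Let $Q^*$ be the cell of $y$, so that (i) holds. Since $K$ is not a single vertex, Lemma~\ref{key} shows that $y$ is adjacent to $K$ rather than to $K'$. The same lemma, together with (i), shows that all neighbours of $K$ in $Y\setminus Q^*$ are adjacent to the same side of $K$. This gives (ii).

Otherwise (i) holds for any choice of $Q^*$, and it suffices to show that at most one cell is adjacent to both sides of $K$. Suppose that there are two such cells, containing $y,y'$ and $z,z'$, respectively, where $y,z$ are adjacent to one side and $y',z'$ to the other. A shortest path from $y$ to $z$ through $K$ has an odd number of vertices and fewer than five. So it is $ybz$ for some $b\in K$. Then $y'ybzz'$ is an induced $P_5$, a contradiction.
\end{proof}

\begin{theorem}\label{p5}
Two-sided instances can be solved in polynomial time. Consequently, for every $r$, \textsc{List $4$-Colouring} is polynomial-time solvable for $(P_5+rP_2)$-free graphs and for $(P_5+P_3+rP_1)$-free graphs.
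\end{theorem}

\begin{proof}
Create a variable for each component of $G-A$ and for each component of $G-B$. Its values are the colourings of the shared blocks of this component. Each cell $Q$ lies in one component of each kind. We impose on these two variables the constraint that their values extend to $Q$ and to the unshared blocks adjacent to $Q$. This constraint can be computed by trying all colourings of $Q$. The resulting problem is satisfiable if and only if $(G,L)$ has a colouring.

We verify the hypotheses of Lemma~\ref{csp} for a component $\Gamma$ of $G-A$, the other case being symmetric.

If $\Gamma$ has at most two cells, then its variable lies in at most two constraints, and we take only the two trivial tests. The number of blocks is bounded, because $\Gamma$ has at most eight vertices in $Y$ and no block is dominated.

If $\Gamma$ has at most one shared block, then its domain has at most two values. We take all subsets as tests, and all constraints are tame at $\Gamma$.

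Otherwise, let $Q^*$ be given by Lemma~\ref{structure}. The one-vertex shared blocks have distinct neighbourhoods in $Q^*$, so there are at most $16$ of them and the domain is bounded. For a cell $Q\neq Q^*$, let $F_Q$ consist of the one-vertex shared blocks and, if there is a shared block with an edge, of its side adjacent to $Q$. For $i\in\{3,4\}$, let $T_i(Q)$ be the set of values that give all of $F_Q$ the colour $i$. As non-trivial tests we take the sets
\[
T_3(Q),\qquad T_4(Q),\qquad T_3(Q)\cup T_4(Q)\qquad(Q\neq Q^*).
\]
If $F_Q\neq F_{Q'}$, then these two sets share a vertex and contain opposite sides of a block. They cannot both be monochromatic, and so the tests form a laminar family.

By Lemma~\ref{structure}, a vertex of $Q\neq Q^*$ either has no neighbour in a shared block of $\Gamma$, or its neighbours in these blocks carry exactly the colours that appear on $F_Q$. So the constraint of $Q$ depends on the value of $\Gamma$ only through the set of colours on $F_Q$, and it is most restrictive when both colours appear. It follows that this constraint is tame at $\Gamma$. Only the constraint of $Q^*$ can be wild at $\Gamma$, and Lemma~\ref{csp} applies.

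The last assertion follows from Theorem~\ref{sat} and Lemma~\ref{reduce}.
\end{proof}

\section{Hardness results}\label{sec:hard}

Both reductions follow the same scheme. We build an instance whose vertex set consists of an independent set $C$ of big vertices and four independent sets $X_{12}$, $X_{34}$, $X_{13}$ and $X_{24}$, where the vertices of $X_\tau$ have list $\tau$. We then make $X_{12}$ complete to $X_{34}$ and $X_{13}$ complete to $X_{24}$, and call the resulting graph $G$. These edges are inactive. Finally, we obtain $G^+$ by adding a clique $\{k_1,k_2,k_3,k_4\}$ and joining $k_i$ to each vertex whose list does not contain $i$. Then $G^+$ is $4$-colourable if and only if $(G,L)$ has a colouring.

For an induced path $P$ of $G^+$ with at least two vertices, let $W(P)=V(G^+)\setminus N[V(P)]$. Call a set \emph{thin} if it is contained in $X_\tau\cup C$ for some $\tau$, and put $Z_\tau=X_\tau\cup X_{\overline\tau}\cup C$. Say that $P$ \emph{crosses} $\tau$ if it meets both $X_\tau$ and $X_{\overline\tau}$.

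\begin{observation}\label{rest}
Let $P$ be as above.
\begin{enumerate}[(i)]
\item If $P$ contains $k_i$, then $W(P)$ consists of vertices of $G$ with $i$ in their list. If, in addition, $i$ is in the list of every vertex of $C$, then $W(P)$ is thin.
\item If $P$ is a path of $G$ that crosses $\tau$, then $W(P)\subseteq Z_\sigma$, where $\sigma$ and $\overline\sigma$ are the two remaining lists. Moreover, $W(P)$ is thin unless $V(P)\subseteq Z_\tau$.
\end{enumerate}
\end{observation}

\begin{proof}
For the second part of (i), consider a neighbour of $k_i$ on $P$. If it is $k_j$, then all lists in $W(P)$ contain both $i$ and $j$. Otherwise it lies in some $X_\tau$ with $i\notin\tau$, and then $W(P)$ misses $X_{\overline\tau}$. As $i$ lies in only two of the four pairs, $W(P)$ is thin in both cases. The other statements are immediate from the construction.
\end{proof}

\begin{theorem}\label{hard1}
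\textsc{$4$-Colouring} is $\NP$-complete for $(P_5+P_4)$-free graphs.
\end{theorem}

\begin{proof}
We reduce from satisfiability of formulas whose clauses have the form $\neg p\vee\neg q\vee s$ or $\neg p\vee q\vee s$, and in which a variable $T$ is required to be true and a variable $F$ to be false. This problem is $\NP$-hard. Indeed, given an instance of \textsc{$3$-Sat}, introduce a variable for each literal. The clauses $\neg x\vee\neg\overline x\vee F$ and $\neg T\vee x\vee\overline x$ give opposite literals opposite values, and any original clause can then be written in the second form.

Each variable becomes a vertex of $X_{12}$, with colour $2$ meaning true. For each clause on $p,q,s$, we add a path
\[
p\,a\,b\,c\,b'\,a'\,s
\]
and the edge $cq$, where $a\in X_{24}$, $b,b'\in X_{34}$, $a'\in X_{13}$ and $c\in C$ are new vertices. The list of $c$ is $234$ for a clause of the first form and $134$ for a clause of the second form. In $G^+$, we also add the edges $Tk_1$ and $Fk_2$ to fix the two constants. Observation~\ref{rest} remains valid for all the uses made below.

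We can always colour $a,b,b',a'$ with $4,3,4,3$. The vertex $b$ can take colour $4$ if and only if $p$ is false, and $b'$ can take colour $3$ if and only if $s$ is true. So $c$ can take colour $3$ if and only if $p$ is false, and colour $4$ if and only if $s$ is true. It can take its remaining colour if and only if the literal on $q$ is true. Hence $G^+$ is $4$-colourable if and only if the formula is satisfiable.

Let $P$ be an induced $P_5$ of $G^+$. We show that $W(P)$ induces a $P_4$-free graph. Thin sets induce disjoint unions of stars. So do the sets of vertices of $G$ with $1$ in their list and with $2$ in their list. As all lists on $C$ contain $3$ and $4$, Observation~\ref{rest}(i) handles the case in which $P$ contains some $k_i$.

Let $P$ be a path of $G$. Suppose that it crosses neither $12$ nor $13$. Then it uses only edges of the clause gadgets, and it avoids $X_{34}$ or $X_{12}$. Outside $X_{34}$, these edges form a disjoint union of stars. Outside $X_{12}$, they form the paths $abcb'a'$, which cross $13$. So $P$ crosses $12$ or $13$ after all.

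The set $Z_{13}$ induces a complete bipartite graph together with isolated vertices, which is $P_4$-free. If $P$ crosses $12$, then $W(P)\subseteq Z_{13}$. If $P$ crosses $13$, then $V(P)\not\subseteq Z_{13}$, and so $W(P)$ is thin by Observation~\ref{rest}(ii).
\end{proof}

\begin{theorem}\label{hard2}
\textsc{$4$-Colouring} is $\NP$-complete for graphs that are both $(P_5+P_3+P_2)$-free and $(P_6+P_3)$-free.
\end{theorem}

\begin{proof}
We reduce from \textsc{Monotone Not-All-Equal $3$-Sat} \cite{Sch78}. Given triples of variables, this problem asks to colour the variables with $1$ and $2$ so that no triple is monochromatic.

Each variable becomes a vertex $x\in X_{12}$. A \emph{wire of length $\ell$} from $x$ is a path $xv_1\cdots v_\ell$ on new vertices $v_1,\dots,v_\ell$. Their lists and \emph{standard colours} follow one of two patterns of period four:
\[
\begin{array}{l|cccc|cccc}
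 &\multicolumn{4}{c|}{\text{lists}}&\multicolumn{4}{c}{\text{standard colours}}\\ \hline
\text{forward wire}&24&34&13&12&4&3&1&2\\
\text{backward wire}&13&34&24&12&3&4&2&1
\end{array}
\]
The standard colouring of a wire is proper for either colour of $x$. It is forced if the wire is forward and $x$ has colour $2$, or if the wire is backward and $x$ has colour $1$. In the other two cases, it is also proper to give every $v_j$ its non-standard colour.

For each triple, we add forward wires of lengths $2,3,4$, one from each of its variables, and join their last vertices to a new vertex of $C$. We do the same with backward wires of lengths $3,4,5$ and a second new vertex of $C$. All vertices of $C$ have list $123$. The standard colours on the three neighbours of a vertex of $C$ are $1$, $2$ and $3$ in some order. So this vertex can be coloured if and only if one of its wires is not forced. Hence $(G,L)$ has a colouring if and only if the triples can be made non-monochromatic.

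\begin{claim}\label{cross}
Every induced $P_5$ of $G$ crosses $12$ or $13$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{cross}]
We may assume that the path uses no inactive edge. On wires of the same direction, vertices whose positions differ by $2$ have complementary lists, where the variable has position $0$. If the middle vertex of the path is not in $C$, then the path contains three consecutive vertices of a wire, since all wires have length at least $2$. If the middle vertex is in $C$, then the path contains the last two vertices of two wires of the same direction whose lengths differ by $1$ or $2$. In both cases, two of its vertices have positions differing by $2$.
\end{proof}

Each vertex of $G$ outside $C$ has at most one neighbour in $C$, and each vertex of $C$ has at most one neighbour in each $X_\tau$. So thin sets induce graphs of maximum degree at most $1$. The same is true of $X_{24}\cup X_{34}$, the set of vertices with $4$ in their list. By Observation~\ref{rest}(i), if a path $P$ contains some $k_i$, then $W(P)$ contains no induced $P_3$.

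Now consider $G[Z_\tau]$. In this graph, the neighbours of a vertex of $C$ form a clique, and so such a vertex can only be an end of an induced path. The rest of the graph is complete bipartite. It follows that $G[Z_\tau]$ is $P_6$-free. It also follows that each induced $P_3$ in it meets both $X_\tau$ and $X_{\overline\tau}$. Only vertices of the independent set $C$ can be anticomplete to such a $P_3$, so $G[Z_\tau]$ is $(P_3+P_2)$-free.

If $P$ is an induced $P_5$ of $G$, then $W(P)\subseteq Z_\sigma$ for some $\sigma$, by Claim~\ref{cross} and Observation~\ref{rest}(ii). So $G^+$ is $(P_5+P_3+P_2)$-free. If $P$ is an induced $P_6$ of $G$, then it crosses some $\tau$ and is not contained in $Z_\tau$, and hence $W(P)$ is thin. So $G^+$ is $(P_6+P_3)$-free.
\end{proof}

\section{Dichotomy}

We now combine the results of the previous sections.

\begin{proof}[Proof of Theorems~\ref{list} and~\ref{plain}]
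\textsc{$4$-Colouring} is a special case of \textsc{List $4$-Colouring}, and both are in $\NP$. If $H$ is not a linear forest, then both are $\NP$-complete \cite{EHK98,LG83}. So let $H$ be a linear forest.

Suppose first that $H$ is $P_6$-free. If no component of $H$ is $P_5$, then $H\ssi rP_4$ for some $r$, and Theorem~\ref{p4} applies. Otherwise write $H=P_5+H'$. If $H'$ contains an induced $P_4$ or $P_3+P_2$, then both problems are $\NP$-complete by Theorem~\ref{hard1} or Theorem~\ref{hard2}. If it contains neither, then $H'\ssi rP_2$ or $H'\ssi P_3+rP_1$ for some $r$, and Theorem~\ref{p5} applies.

Suppose now that $H$ contains an induced $P_6$. Then \textsc{List $4$-Colouring} is $\NP$-complete \cite{GPS14}, which completes the proof of Theorem~\ref{list}. If $H$ contains an induced $P_7$, then \textsc{$4$-Colouring} is $\NP$-complete \cite{Hua16}. Otherwise write $H=P_6+H'$. If $H'$ contains an induced $P_3$, then Theorem~\ref{hard2} applies. If $H'$ has no vertices, then \textsc{$4$-Colouring} is polynomial-time solvable \cite{CSZ24}. This leaves $H'=sP_2+tP_1$ with $s+t\geq1$.
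\end{proof}

\section{Concluding remarks and open problems}

The classification of \textsc{$4$-Colouring} would be completed by a positive answer to the following question.

\begin{open}
Is \textsc{$4$-Colouring} polynomial-time solvable for $(P_6+rP_2)$-free graphs, for every $r\geq1$?
\end{open}

The smallest graph we leave open is $P_6+P_1$. Since \textsc{List $4$-Colouring} is hard for $P_6$-free graphs, an algorithm would have to use the fact that a colour missing from a list is carried by a precoloured neighbour. Theorem~\ref{sat} does not preserve this property, as it may remove a colour without exhibiting such a neighbour. A version of saturation that does preserve it seems the natural next step.

The degrees of our polynomials come from Theorem~\ref{sat} and are very large, and we made no attempt to optimise them. It would be interesting to know how fast they must grow with $r$.

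\end{document}
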